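\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,wasysym}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{crl}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exam}{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\nc}{\newcommand}
\nc{\fin}{\hfill\ensuremath{\diameter}}
\nc{\ot}{\otimes}\nc{\C}{\mathbb C}\nc{\F}{\mathbb F}\nc{\hb}{\hbar}
\nc{\mc}{\mathcal}\nc{\mf}{\mathfrak}\nc{\ol}{\overline}\nc{\eps}{\varepsilon}
\nc{\fa}{\mf a}\nc{\fb}{\mf b}\nc{\fc}{\mf c}\nc{\fd}{\mf d}\nc{\fe}{\mf e}
\nc{\fg}{\mf g}\nc{\fj}{\mf j}\nc{\fk}{\mf k}\nc{\fl}{\mf l}\nc{\fm}{\mf m}
\nc{\fn}{\mf n}\nc{\fp}{\mf p}\nc{\fq}{\mf q}\nc{\fr}{\mf r}\nc{\fs}{\mf s}
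\nc{\ft}{\mf t}\nc{\fu}{\mf u}\nc{\fz}{\mf z}
\nc{\ad}{\operatorname{ad}}\nc{\id}{\mathrm{id}}\nc{\End}{\operatorname{End}}
\nc{\Hom}{\operatorname{Hom}}\nc{\Aut}{\operatorname{Aut}}\nc{\pr}{\operatorname{pr}}
\nc{\dist}{\operatorname{dist}}\nc{\Co}{\operatorname{Coind}}
\nc{\la}{\langle}\nc{\ra}{\rangle}

\begin{document}

\title[Quantization of solutions of the classical reflection equation]{Every constant solution of the classical reflection equation\\ can be quantized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a finite-dimensional complex Lie algebra with a classical r-matrix $r$. By a theorem of P.~Etingof and D.~Kazhdan, $r$ is the first-order term of a solution $R$ of the Yang-Baxter equation. We prove the boundary analogue: $R$ can be chosen so that every constant solution of the classical reflection equation, invertible or not and with values in any algebra, is the limit of a solution $K$ of the reflection equation. The solution $K$ comes with a coideal subalgebra of $U_\hb(\fg)$. If the classical solution is an automorphism of $\fg$, then $K$ is a universal K-matrix in the sense of M.~Balagovi\'c and S.~Kolb. This determines the classical limits of quasitriangular coideal subalgebras with no assumption of semisimplicity, no restriction on $r$ and no involution. The proof reduces the problem to five types of pairs of Lagrangian subalgebras, two of which are treated by means of A.~Premet's multiplicity-free primitive ideals.
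\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{quasitriangular Lie bialgebra} is a Lie algebra $\fg$, here always complex and finite-dimensional, with a solution $r\in\fg\ot\fg$ of the classical Yang-Baxter equation such that $r+r_{21}$ is invariant. Its cobracket is $\delta(x)=[x\ot1+1\ot x,r]$. Etingof and Kazhdan \cite{EK96} proved that every such $r$ is the first-order term of a universal R-matrix. In the presence of a boundary the Yang-Baxter equation is accompanied by the \emph{reflection equation} \cite{Ch84,Sk88}, and R-matrices by \emph{K-matrices}.

Most of what is known about constant K-matrices concerns semisimple $\fg$ with the standard r-matrix. Matrix solutions were found or classified for classical types in \cite{NS95,Mu02,AM23}. The coideal subalgebras which quantize symmetric pairs \cite{Le99,Ko14} have universal K-matrices \cite{BW18,BK19,Ko20}; see \cite{AV22} for the Kac-Moody case and \cite{En07,DNTY19} for an approach through the cyclotomic Knizhnik-Zamolodchikov equation. Regelskis and Vlaar \cite{RV20} found that involutions are not needed, since the construction works for all generalized Satake diagrams. They conjectured that these diagrams account for all quasitriangular coideal subalgebras of $U_q(\fg)$, and asked for a Lie-theoretic explanation of the underlying subalgebras $\fk\subseteq\fg$.

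Behind this lies a question that makes sense for every $(\fg,r)$: which classical data are limits of K-matrices? There is an obvious necessary condition, the classical reflection equation (cf.~\cite{Sc16}). The purpose of this paper is to show that it is always sufficient.

There was reason to doubt this. A classical solution is a point at which a Poisson structure vanishes, and a quantum solution is a character of its quantization \cite{DM03,KS09}. For general Poisson structures the passage from one to the other is obstructed \cite{Wi07}. Accordingly, our proof does not give a universal formula. It depends on the structure theory of finite-dimensional Lie algebras.

\subsection{The reflection equation and its classical limit}

Let $A$ be a unital associative $\C$-algebra with a homomorphism $U(\fg)\to A$, which we omit from the notation. Tensor products over $\C[[\hb]]$ are completed. For $R\equiv1+\hb r \bmod \hb^2$ and $K\in A[[\hb]]$ the reflection equation reads
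\begin{equation}\label{RE}
R_{21}K_2RK_1=K_1R_{21}K_2R,\qquad K_1=K\ot1,\quad K_2=1\ot K.
\end{equation}
If $K\equiv\kappa \bmod\hb$, its first-order term is the \emph{classical reflection equation}
\begin{equation}\label{CRE}
[\,r_{21}\kappa_2+\kappa_2r,\ \kappa_1\,]=0\qquad\text{in }A\ot A.
\end{equation}
A closed subalgebra $B\subseteq U(\fg)[[\hb]]$ \emph{quantizes} a Lie subalgebra $\fk\subseteq\fg$ if $B\cap\hb U(\fg)[[\hb]]=\hb B$ and $B/\hb B=U(\fk)$. We write $\Delta_0$ for the undeformed coproduct. For $\sigma\in\Aut(\fg)$ let $U(\fg)\rtimes\la\sigma\ra$ be obtained by adjoining an invertible element $\sigma$ with $\sigma x\sigma^{-1}=\sigma(x)$ and $\Delta_0(\sigma)=\sigma\ot\sigma$.

\begin{thrm}\label{main}
Let $(\fg,r)$ be a quasitriangular Lie bialgebra. There is a quasitriangular Hopf algebra $U_\hb(\fg)=(U(\fg)[[\hb]],\Delta,R)$, with $\Delta=J_\fg^{-1}\Delta_0J_\fg$, $J_\fg\equiv1\bmod\hb$ and $R\equiv1+\hb r\bmod\hb^2$, such that for every $A$ and every $\kappa\in A$ the following are equivalent:
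\begin{enumerate}
\item The element $\kappa$ satisfies \eqref{CRE}.
\item There is a solution $K\in A[[\hb]]$ of \eqref{RE} with $K\equiv\kappa\bmod\hb$.
\item There are $K\in A[[\hb]]$ with $K\equiv\kappa\bmod\hb$ and a right coideal subalgebra $B\subseteq U_\hb(\fg)$, quantizing the centralizer of $\kappa$ in $\fg$, such that
\begin{gather}
Kb=bK\qquad\text{for all }b\in B,\label{K1}\\
R_{21}K_2R\in B\ot A[[\hb]].\label{K2}
\end{gather}
\end{enumerate}
If these hold for $\kappa=\sigma$ in $A=U(\fg)\rtimes\la\sigma\ra$, then in {\rm(iii)} one can also achieve
\begin{equation}\label{K3}
\Delta(K)=R_{21}K_2RK_1 .
\end{equation}
\end{thrm}

Equations \eqref{K1}--\eqref{K3} are the axioms of a \emph{quasitriangular coideal subalgebra} \cite{BK19,Ko20}, with the twisting automorphism absorbed into $K$ as in \cite[Sec.~1.1]{RV20}. The following consequence involves no Lie theory in its statement.

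\begin{crl}\label{matrix}
Let $V$ be a finite-dimensional complex vector space and let $r\in\End(V\ot V)$ satisfy the classical Yang-Baxter equation. There is a solution $R\equiv1+\hb r\bmod\hb^2$ of the Yang-Baxter equation such that every solution $\kappa\in\End(V)$ of \eqref{CRE} is the constant term of a solution $K\in\End(V)[[\hb]]$ of \eqref{RE}.
\end{crl}

We also obtain a description of the subalgebras $\fk$ that occur.

\begin{crl}\label{limits}
Let $\fk\subseteq\fg$ be a subalgebra and $\sigma\in\Aut(\fg)$. The following are equivalent:
\begin{enumerate}
\item There is a quasitriangular coideal subalgebra $(B,K)$ of $U_\hb(\fg)$ such that $B$ quantizes $\fk$ and $K\equiv\sigma\bmod\hb$.
\item We have $\fk\subseteq\fg^\sigma$, $\ \delta(\fk)\subseteq\fk\ot\fg+\fg\ot\fk$ and $r_{21}+(\id\ot\sigma)(r)\in\fk\ot\fg$.
\end{enumerate}
If $r+r_{21}$ is nondegenerate, they hold precisely if $\sigma$ satisfies \eqref{CRE} and $\fk=\fg^\sigma$.
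\end{crl}

So in the nondegenerate case, which includes all Belavin-Drinfeld r-matrices, $\fk$ is always a fixed-point subalgebra, and \eqref{CRE} is the only condition on the automorphism.

These are existence results, over $\C[[\hb]]$ and without spectral parameter. We do not classify the K-matrices with a given limit, and we do not address the conjecture of \cite{RV20}. The R-matrix is a specific one, depending only on $(\fg,r)$ and an associator. Some such choice is necessary, see Remark~\ref{rmk:final}.

\subsection{Outline}

In Section~\ref{sec:Lie} we express \eqref{CRE} in terms of Lagrangian subalgebras of the double, following Drinfeld's description of Poisson homogeneous spaces \cite{Dr93}. We then determine the pairs of Lagrangian subalgebras that cannot be broken into smaller ones (Theorem~\ref{thm:primitive}). The arguments borrow from the classification of Lagrangian subalgebras in the reductive case \cite{Ka00,De01}, from the structure theory of quadratic Lie algebras \cite{MR85,KO06}, and from the induction used in the orbit method \cite{Du82}.

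In Section~\ref{sec:P} we attach an algebra in the Drinfeld category to each pair and show that it has a distinguished flat quotient (Theorem~\ref{thm:pairs}). The algebras themselves go back to \cite{EK95,LS15,Se16}. The one deep external result needed for the quotient is Premet's theorem \cite{Pr14}.

In Section~\ref{sec:K} we construct $U_\hb(\fg)$ by a variant of the method of \cite{EK96}, then $B$ and $K$, and prove the results stated above. For earlier work on quantizing Lie coideal subalgebras see \cite{CG06,Oh10}.

Appendix~\ref{app} holds two lemmas on formal deformations. Definitions, examples and remarks are closed by $\diameter$.

\section{Quadratic Lie algebras and pairs of Lagrangian subalgebras}\label{sec:Lie}

A \emph{quadratic} Lie algebra is a finite-dimensional Lie algebra $\fd$ with a nondegenerate invariant symmetric form $\la\,,\ra$. We denote the inverse tensor by $t\in\fd\ot\fd$, and write $\fd^-$ for $\fd$ with the form negated. A subspace $\fc$ is \emph{isotropic}, \emph{coisotropic} or \emph{Lagrangian} if $\fc\subseteq\fc^\perp$, $\fc\supseteq\fc^\perp$ or $\fc=\fc^\perp$, respectively.

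If $\fc$ is a coisotropic subalgebra, then $\fc^\perp$ is an ideal of $\fc$ and $\fc/\fc^\perp$ is quadratic. Sending a subspace $\fu\subseteq\fd$ to the image of $\fu\cap\fc$ in $\fc/\fc^\perp$ commutes with taking orthogonals. Hence, for any Lagrangian subalgebra $\fb$,
\begin{equation}\label{bc}
\fb_\fc:=\fc^\perp+(\fb\cap\fc)
\end{equation}
is again a Lagrangian subalgebra.

By a \emph{pair} $(\fa,\fb)$ we mean two Lagrangian subalgebras of $\fd$. We put $\fk=\fa\cap\fb$ and $\dist(\fa,\fb)=\dim\fa/\fk$.

\begin{defn}
A Lagrangian subalgebra $\fl$ \emph{lies between} $\fa$ and $\fb$ if $\fl=(\fa\cap\fl)+(\fl\cap\fb)$. The pair $(\fa,\fb)$ is \emph{primitive} if $\fa\ne\fb$, the subspace $\fa+\fb$ generates $\fd$, and no Lagrangian subalgebra other than $\fa$ and $\fb$ lies between them. \fin
\end{defn}

\begin{lemma}\label{lem:between}
Let $(\fa,\fb)$ be a pair.
\begin{enumerate}
\item If $\fl$ lies between $\fa$ and $\fb$, then $\fk\subseteq\fl$ and $\dist(\fa,\fl)+\dist(\fl,\fb)=\dist(\fa,\fb)$.
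\item If the pair is primitive and $\fc$ is a proper subalgebra containing $\fa$, then $\fb\cap\fc=\fk$ and $\fa=\fk+\fc^\perp$.
\item If the pair is primitive and $\fa,\fb$ are semisimple, then the centre of $\fk$ contains no $z$ for which $\ad z\in\End(\fd)$ is nonzero and diagonalizable with integer eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $\fk$ is orthogonal to $\fl$, so it lies in $\fl$. Thus $\dim\fl=\dim(\fa\cap\fl)+\dim(\fl\cap\fb)-\dim\fk$, which is the claim.

(ii) Since $\fc^\perp\subseteq\fa$, the subalgebra $\fb_\fc$ lies between $\fa$ and $\fb$. It differs from $\fb$ because $\fb\not\subseteq\fc$. So it equals $\fa$.

(iii) Such a $z$ gives a decomposition $\fd=\fd_-\oplus\fd_0\oplus\fd_+$ by the sign of the eigenvalue. It is compatible with $\fa$ and $\fb$, and $\fk\subseteq\fd_0$. Then $\fd_+\subseteq\fk^\perp=\fa+\fb$, so $\fd_+=(\fa\cap\fd_+)+(\fb\cap\fd_+)$. Hence the Lagrangian subalgebra $(\fa\cap\fd_0)\oplus\fd_+$ lies between $\fa$ and $\fb$. It has the nonzero nilpotent ideal $\fd_+$, so it is neither of them.
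\end{proof}

\subsection{The classical reflection equation and the double}\label{sec:double}

Let $(\fg,r)$ be quasitriangular and let $\fd=\fg\oplus\fe$, with $\fe=\fg^*$, be its Drinfeld double. We give $\fd$ the negative of the usual form. In terms of dual bases,
\[
t=r_\fd+(r_\fd)_{21},\qquad r_\fd=-\textstyle\sum_i x^i\ot x_i\in\fe\ot\fg .
\]
The r-matrices $r$ and $-r_{21}$ define the same cobracket. They give Lie algebra homomorphisms $\pi,\pi':\fd\to\fg$, equal to the identity on $\fg$, with $\pi(\eta)=(\eta\ot\id)(r)$ and $\pi'(\eta)=-(\id\ot\eta)(r)$ for $\eta\in\fe$, see \cite{RS88}. We have
\begin{equation}\label{pis}
(\pi\ot\pi)(r_\fd)=-r_{21},\qquad(\pi\ot\pi')(t)=0 .
\end{equation}
For a subalgebra $\fk\subseteq\fg$ let $\fk^\circ\subseteq\fe$ be its annihilator. The Lagrangian subspace $\fk\oplus\fk^\circ$ is a subalgebra precisely if $\fk$ is a \emph{Lie coideal}, that is, $\delta(\fk)\subseteq\fk\ot\fg+\fg\ot\fk$. It then lies between $\fg$ and $\fe$.

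Let $\fd$ act on $A$ by $z\cdot a=\pi'(z)a-a\pi(z)$.

\begin{lemma}\label{lem:CRE}
Let $\kappa\in A$. The subspace $\fk\oplus\fk^\circ$ annihilates $\kappa$ if and only if
\begin{equation}\label{datum}
[\fk,\kappa]=0\qquad\text{and}\qquad r_{21}\kappa_2+\kappa_2r\in\fk\ot A .
\end{equation}
If $\kappa$ satisfies \eqref{CRE}, then its centralizer $\fk$ in $\fg$ satisfies \eqref{datum} and is a Lie coideal.
\end{lemma}

\begin{proof}
For $\eta\in\fe$ we have $(\eta\ot\id)(r_{21}\kappa_2+\kappa_2r)=-\eta\cdot\kappa$, which gives the first claim. For the centralizer $\fk$, condition \eqref{datum} is a restatement of \eqref{CRE}. The annihilator $\fc$ of $\kappa$ in $\fd$ is then a subalgebra containing $\fk\oplus\fk^\circ$, with $\fg\cap\fc=\fk$ and $\fc^\perp\subseteq\fk\oplus\fk^\circ$. So the Lagrangian subalgebra $\fg_\fc$ of \eqref{bc} is contained in $\fk\oplus\fk^\circ$, and therefore equals it.
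\end{proof}

\begin{exam}\mbox{}
\begin{enumerate}
\item Any involution $\sigma$ of $\fg$ with $(\sigma\ot\sigma)(r)=r_{21}$ satisfies \eqref{CRE}, since $r_{21}+(\id\ot\sigma)(r)=((\id+\sigma)\ot\id)(r_{21})$. An instance is the Chevalley involution with the standard r-matrix.
\item Let $\fg=\mf{sl}_3$ and $\sigma(E_{ij})=E_{i+1,j+1}$, with indices modulo $3$. Let $\fp=\{x\,|\,x_{31}=x_{32}=0\}$, with nilradical $\fn$. In $\fd=\fg\oplus\fg^-$ the subalgebra
\[
\fe=\{(x,y)\,|\,x\in\fp,\ y-\sigma(x)\in\sigma(\fn)\}
\]
is a Lagrangian complement of the diagonal. It defines the Cremmer-Gervais r-matrix, and $\pi,\pi'$ are the two projections. The graph of $\sigma$ meets the diagonal in dimension $2$ and $\fe$ in dimension $6$, so it equals $\fk\oplus\fk^\circ$ with $\fk=\fg^\sigma$. Thus $\sigma$, which has order $3$, satisfies \eqref{CRE}, and Theorem~\ref{main} gives a universal K-matrix for a quantization of a Cartan subalgebra. The subalgebras of $\mf{sl}_3$ defined by generalized Satake diagrams all have dimension at least $3$. For matrix solutions with the Cremmer-Gervais R-matrix see \cite{MY10}. \fin
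\end{enumerate}
\end{exam}

\subsection{Primitive pairs}

The next lemma is known in essence, see \cite{MR85,KO06}.

\begin{lemma}\label{lem:structure}
Suppose the quadratic Lie algebra $\fd$ has no simple ideals.
\begin{enumerate}
\item For every coisotropic subalgebra $\fc$, the radical of $\fc/\fc^\perp$ is coisotropic.
\item If $\fj$ is a maximal isotropic ideal, then $[\fj^\perp,\fj^\perp]\subseteq\fj$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\fr$ be the radical of $\fd$. The $\fd$-module $\fr^\perp\cong(\fd/\fr)^*$ is semisimple. A complement of $\fr\cap\fr^\perp$ in it is an ideal meeting $\fr$ trivially, hence a semisimple ideal, hence zero. So $\fr$ is coisotropic, and so is the image of $\fr\cap\fc$ in $\fc/\fc^\perp$.

(ii) The algebra $\fd_1=\fj^\perp/\fj$ has no nonzero $\fd$-stable isotropic ideal. The nilpotent ideal $\fn=[\fd_1,\operatorname{rad}\fd_1]$ is $\fd$-stable, so $\fn\cap\fn^\perp=0$ and $\fd_1=\fn\oplus\fn^\perp$ as Lie algebras. This forces $\fn=[\fn,\fn]$, so $\fn=0$. Thus the radical of $\fd_1$ is its centre $[\fd_1,\fd_1]^\perp$, and $\fd_1$ is reductive. By (i) the centre contains $[\fd_1,\fd_1]$, so $\fd_1$ is abelian.
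\end{proof}

In the following list $\fs$ is a simple Lie algebra and $\fp=\fm\oplus\fn$ is a maximal parabolic subalgebra. The opposite parabolic is $\fp^-$, and $x\mapsto x_\fm$ is the projection of either one to $\fm$.

\begin{thrm}\label{thm:primitive}
Up to isomorphism and interchange of $\fa$ and $\fb$, a primitive pair is of one of the following types.
\begin{enumerate}[label={\rm(\Roman*)}]
\item $\fd=\fs\oplus\fs^-$, $\ \fa=\{(x,y)\in\fp\oplus\fp\,|\,x_\fm=y_\fm\}$ and $\fb$ is the diagonal. Here $\fk\cong\fp$.
\item $\fd=\fs\oplus\fm^-$, $\ \fa=\{(x,x_\fm)\,|\,x\in\fp\}$ and $\fb=\{(x,x_\fm)\,|\,x\in\fp^-\}$. Here $\fk\cong\fm$.
\item $\fd=\fb\ltimes\fb^*$ and $\fa=\fk\oplus\fk^\circ$, where $\fk^\circ\subseteq\fb^*$ is the annihilator of $\fk$.
\item $\fd$ is semisimple and $\fb=\exp(\ad x)(\fb_0)$, where $\fa$ and $\fb_0$ are the fixed-point subalgebras of involutions that negate the form.
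\item $\fd=\fa\ltimes\fa^*$ and $\fb=\exp(\ad x)(\fb_0)$, where $\fb_0=\fa$.
\end{enumerate}
In types {\rm(I)--(III)} we have $H^2(\fk,\C)=0$. In types {\rm(IV)} and {\rm(V)} the Lie algebra $\fk_0=\fa\cap\fb_0$ is semisimple, and $[y,x]=2x$ for some $y\in\fk_0$.
\end{thrm}

\begin{proof}
Recall that $H^2(\fk,\C)=0$ if $\fk$ is reductive with centre of dimension at most one. The same holds for a maximal parabolic subalgebra of a semisimple Lie algebra, whose cohomology is that of its Levi factor. A simple ideal of $\fd$ is nondegenerate, hence an orthogonal direct summand. We distinguish three cases.

\smallskip
\emph{Case 1: $\fd=\fs\oplus\fd'$ with $\fs$ simple, and $\fa$ does not project onto $\fs$.}
Let $\pr,\pr'$ be the two projections. The subalgebra $\pr(\fa)^\perp=\fa\cap\fs$ is isotropic, hence solvable by Cartan's criterion. So $\pr(\fa)$ contains the nilradical of a Borel subalgebra. By the standard description of such subalgebras, $[\fq,\fq]\subseteq\pr(\fa)\subseteq\fq$ for a parabolic $\fq\ne\fs$. For each maximal parabolic $\fp\supseteq\fq$, with nilradical $\fn$, Lemma~\ref{lem:between}(ii) gives
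\begin{equation}\label{case1}
\fk=\fb\cap(\fp\oplus\fd'),\qquad\fa=\fk+\fn .
\end{equation}
Hence $\fa+\fb\subseteq\fs\oplus\pr'(\fb)$, so that $\pr'(\fb)=\fd'$. If also $\pr(\fb)=\fs$, then $\fb$ is the graph of an isomorphism $\fs^-\cong\fd'$ and the pair is of type (I).

Otherwise $\pr(\fb)$ lies in a maximal parabolic $\fp'$, with nilradical $\fn'$, and $\fb=\fk+\fn'$. In particular $\pr'(\fk)=\fd'$. Choose a Cartan subalgebra in $\fq\cap\fp'$ and simple roots for which $\fq$ is standard. By \eqref{case1} we have $[\fq,\fq]\subseteq\fp'+\fn$, so every root of $\fq$ that is not a root of $\fn$ is a root of $\fp'$. If $\fq$ were not maximal, then by varying $\fp$ we would find that all simple roots and all negative roots of $\fq$ are roots of $\fp'$. This would give $\fa+\fb\subseteq\fp'\oplus\fd'$, which is excluded.

So $\fq=\fp$ and $\fm\subseteq\fp'\ne\fp$, whence $\fp'=\fp^-$. Since $\pr(\fa)$ is coisotropic and $[\fp,\fp]$ is not, $\pr(\fa)=\fp$. Now $\fa=\fk\oplus\fn$ shows that $\fk$ is Lagrangian in $\fm\oplus\fd'$ and projects onto both summands. It is therefore the graph of an isomorphism $\fm^-\cong\fd'$, and the pair is of type (II).

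\smallskip
\emph{Case 2: $\fd$ has simple ideals, and $\fa$ and $\fb$ project onto all of them.}
Write $\fd=\fd_s\oplus\fd'$, where $\fd_s$ is the sum of the simple ideals. Let $\fc,\fc'$ be the projections of $\fa$ to the two summands. They are coisotropic there, and $\fa$ induces an isomorphism $(\fc/\fc^\perp)^-\cong\fc'/\fc'^\perp$. The algebra $\fc$ is semisimple, because its radical projects to zero in each simple ideal. By Lemma~\ref{lem:structure}(i) both quotients vanish. So $\fa=(\fa\cap\fd_s)\oplus(\fa\cap\fd')$, and likewise for $\fb$. The subalgebra $(\fa\cap\fd_s)\oplus(\fb\cap\fd')$ lies between $\fa$ and $\fb$, so $\fa$ and $\fb$ agree in one of the two summands. As they generate $\fd$, that summand is zero. Thus $\fd=\fd_s$.

Each simple ideal of $\fa$ is embedded diagonally in a set of simple ideals of $\fd$, and these sets form a partition. Since $\fa$ is Lagrangian, each set has two elements. Hence $\fa=\fd^\alpha$ for an involution $\alpha$ negating the form, and similarly $\fb=\fd^\beta$.

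Take the Jordan decomposition $\beta\alpha=\exp(2\ad x)\gamma$, with $\gamma$ semisimple and $x\in\fd^\gamma$ nilpotent. Conjugation by $\alpha$ inverts both factors. So $\alpha(x)=-x$, and $\beta_0=\gamma\alpha$ is an involution negating the form, with $\beta=\exp(\ad x)\beta_0\exp(-\ad x)$. Put $\fb_0=\fd^{\beta_0}$. By the Jacobson-Morozov theorem there is $y'$ in the reductive algebra $\fd^\gamma$ with $[y',x]=2x$. Then $y=\frac12(y'+\alpha(y'))$ lies in $\fk_0=(\fd^\gamma)^\alpha$ and $[y,x]=2x$.

The algebra $\fk_0$ is the Lie algebra of a reductive subgroup of $\Aut(\fd)$. If it were not semisimple, its centre would contain $z\neq0$ with $\ad z$ diagonalizable with integer eigenvalues. The $(-1)$-eigenspace of $\alpha$ in $\fd^\gamma$ is dual to $\fk_0$, so $z$ would be central in $\fd^\gamma$. Since $\fd^\gamma$ contains $x$ and $\fk$, the element $z$ would lie in the centre of $\fk$, against Lemma~\ref{lem:between}(iii). So the pair is of type (IV).

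\smallskip
\emph{Case 3: $\fd$ has no simple ideals.}
Let $\fj$ be a maximal isotropic ideal, and suppose that $\fa+\fj$ and $\fb+\fj$ are both proper. By Lemma~\ref{lem:between}(ii), $\fa+\fb$ lies in the subalgebra $\fk+\fj^\perp$, which must then equal $\fd$. By Lemma~\ref{lem:structure}(ii) the Lagrangian subalgebra $\fj+(\fa\cap\fj^\perp)$ is normalized by $\fj^\perp$. It is also normalized by $\fk$, so it is an ideal and equals $\fj$. But then $\fj=\fj^\perp$ and $\fa+\fj=\fd$, a contradiction. So we may assume $\fb+\fj=\fd$. Then $\fj$ is Lagrangian, hence abelian, and $\fd=\fb\ltimes\fb^*$ with $\fb^*=\fj$.

Suppose $\fa+\fj\ne\fd$. Lemma~\ref{lem:between}(ii), applied to the proper subalgebras containing $\fa+\fj$, shows that $\fa=\fk\oplus\fk^\circ$ and that $\fk$ is a maximal subalgebra of $\fb$. If $\fu\subseteq\fk$ is an ideal of $\fb$, then $\fa+\fb$ lies in the subalgebra $\fb\oplus\fu^\circ$, so $\fu=0$. If $\fb$ is semisimple, then $\fk$ is semisimple or maximal parabolic by Morozov's theorem \cite[Ch.~VIII, \S10]{Bo75}. If not, a minimal abelian ideal of $\fb$ is a complement of $\fk$ and a faithful irreducible $\fk$-module. Then $\fk$ is reductive with centre of dimension at most one. In both cases $H^2(\fk,\C)=0$, and the pair is of type (III).

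It remains to consider the case where $\fa+\fj=\fb+\fj=\fd$ for every maximal isotropic ideal $\fj$. Write $\fd=\fa\ltimes\fa^*$. If $\fu$ is an abelian ideal of $\fa$, then $\fu\oplus\fu^\circ$ is a Lagrangian ideal of $\fd$, so $\fu=0$. Hence $\fa$ is semisimple. The subalgebra $\fb$ is another complement of $\fa^*$, so $\fb=\exp(\ad x)(\fa)$ with $x\in\fa^*$ by Whitehead's lemma.

Identify $\fa^*$ with $\fa$ by the Killing form, so that $\fk$ is the centralizer of $x$ in $\fa$. If the semisimple part of $x$ were nonzero, its centralizer would be a proper Levi subalgebra, whose centre is central in $\fk$. This contradicts Lemma~\ref{lem:between}(iii). So $x$ is nilpotent, the Jacobson-Morozov theorem provides $y$, and the pair is of type (V).
\end{proof}

\section{The algebra $P(\fa,\fb)$}\label{sec:P}

Fix a Drinfeld associator $\Phi$ with rational coefficients \cite{Dr90}. It is the exponential of a Lie series without linear term, and $\Phi(x,y)\Phi(y,x)=1$. For a quadratic Lie algebra $\fd$ let $\mc C(\fd)$ be the category of pseudocompact $\C[[\hb]]$-modules (inverse limits of modules of finite length) with a continuous $\fd$-action. It is a braided monoidal category for the completed tensor product, with associativity constraint $\Phi(\hb t_{12},\hb t_{23})$ and braiding $c=\mathrm{flip}\circ e^{\hb t/2}$. We suppress brackets.

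We write $\ol M=M/\hb M$. A module is \emph{flat} if it has no $\hb$-torsion, and a submodule is \emph{saturated} if the quotient is flat. Submodules and ideals are closed, and ideals in $\mc C(\fd)$ are $\fd$-stable. By Nakayama's lemma, a map is surjective if its reduction is, and a map to a flat module is bijective if its reduction is.

\subsection{Quantizable pairs}

For a subalgebra $\fa\subseteq\fd$ put $\ol O_\fa=(U(\fd)/U(\fd)\fa)^*$ and $O_\fa=\ol O_\fa[[\hb]]$. Thus $\ol O_\fa$ is the ring of functions on the formal homogeneous space $Y_\fa$ with tangent space $\fd/\fa$. Denote its product by $\mu$ and evaluation at the origin by $\eps$.

Let $\fa$ be Lagrangian. The map $\mu\circ t$ is equivariant and $\eps\circ\mu\circ t=0$, so
\begin{equation}\label{mut}
\mu\circ t=0 .
\end{equation}
Hence $O_\fa$, with the undeformed product, is a commutative associative algebra in $\mc C(\fd)$, see \cite[Lemma 2.4]{EK95} and \cite[Prop.~1]{LS15}.

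For a pair $(\fa,\fb)$ let $P(\fa,\fb)=O_\fa\ot O_\fb$ be the braided tensor product algebra, whose product is formed with $c_{O_\fb,O_\fa}$. Its reduction is the ring of functions on $Y_\fa\times Y_\fb$. The orbit of the origin is a formal submanifold isomorphic to $Y_\fk$. Let $I_0$ be its ideal.

\begin{defn}
The pair $(\fa,\fb)$ is \emph{quantizable} if $P(\fa,\fb)$ has a saturated two-sided ideal $I$ with $\ol I=I_0$. \fin
\end{defn}

The aim of this section is the following result.

\begin{thrm}\label{thm:pairs}
Every pair in a complex quadratic Lie algebra is quantizable.
\end{thrm}

Because $t=t_{21}$ and $\Phi(x,y)\Phi(y,x)=1$, the plain flip $P(\fa,\fb)\to P(\fb,\fa)$ reverses products. So the order of $\fa$ and $\fb$ is immaterial. The pair $(\fa,\fa)$ is quantizable, since $\mu:P(\fa,\fa)\to O_\fa$ is a homomorphism by commutativity. We will use the following criterion.

\begin{lemma}\label{lem:sandwich}
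Let $P=P(\fa,\fb)$ and let $\varphi:P\to N$ be a morphism of left $P$-modules in $\mc C(\fd)$, with $N$ flat and $\ker\ol\varphi=I_0$. Suppose $\varphi(P)$ lies in a saturated $\C[[\hb]]$-submodule $X$ such that $\ol X\subseteq\ol\varphi(\ol P)$. Then $(\fa,\fb)$ is quantizable.
\end{lemma}

\begin{proof}
By Nakayama's lemma $\varphi(P)=X$, so $I=\ker\varphi$ is a saturated left ideal with $\ol I=I_0$. Since both factors are commutative, the product $m$ of $P$ satisfies $m\circ c=m$ on $P\ot O_\fa$ and on $O_\fb\ot P$. By naturality of $c$ we get $IO_\fa=O_\fa I$ and $IO_\fb=O_\fb I$. So $I$ is two-sided.
\end{proof}

\subsection{Reduction to primitive pairs}

\begin{prop}\label{prop:induce}
Suppose $\fa+\fb$ lies in a subalgebra $\fc$. If $(\fa/\fc^\perp,\fb/\fc^\perp)$ is quantizable in $\fc/\fc^\perp$, then $(\fa,\fb)$ is quantizable.
\end{prop}

\begin{proof}
The functor $\Co=\Hom_\fc(U(\fd),-):\mc C(\fc/\fc^\perp)\to\mc C(\fd)$ preserves flatness and commutes with reduction. Modulo $\fc^\perp\ot\fd+\fd\ot\fc^\perp$, the tensor $t$ is a lift of the corresponding tensor $t'$ of $\fc/\fc^\perp$. By Frobenius reciprocity, the usual maps
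\[
\Co(W_1)\ot\dots\ot\Co(W_n)\to\Co(W_1\ot\dots\ot W_n)
\]
therefore intertwine $t_{ij}$ with $\Co(t'_{ij})$. So $\Co$ is a lax braided monoidal functor. It sends $O_{\fa/\fc^\perp}$ to $O_\fa$ and $O_{\fb/\fc^\perp}$ to $O_\fb$. If $X$ is the flat quotient for the smaller pair, we obtain an algebra homomorphism $P(\fa,\fb)\to\Co(X)$ which reduces to the restriction map onto $\ol O_\fk$. Its kernel is the required ideal.
\end{proof}

\begin{prop}\label{prop:compose}
Let $\fl$ lie between $\fa$ and $\fb$, and let $(\fa,\fl)$ and $(\fl,\fb)$ be quantizable, with ideals $I$ and $I'$. Then the algebra
\[
Z=(O_\fa\ot O_\fl\ot O_\fb)/(I\ot O_\fb+O_\fa\ot I')
\]
is flat, and the homomorphism $P(\fa,\fb)\to Z$ reduces to the restriction map onto $\ol Z\cong\ol O_\fk$. In particular $(\fa,\fb)$ is quantizable.
\end{prop}

\begin{proof}
Put $X=P(\fa,\fl)/I$ and $X'=P(\fl,\fb)/I'$. Then $Z=X\ot_{O_\fl}X'$ is the cokernel of the second map in the bar complex
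\[
X\ot O_\fl\ot O_\fl\ot X'\to X\ot O_\fl\ot X'\to X\ot X' ,
\]
formed in $\mc C(\fd)$. The reduction is exact in the middle, because $\ol O_{\fa\cap\fl}$ is topologically free over $\ol O_\fl$. So $Z$ is flat by Lemma~\ref{lem:flat}.

The ring $\ol Z$ is the ring of functions on the fibre product of $Y_{\fa\cap\fl}$ and $Y_{\fl\cap\fb}$ over $Y_\fl$. This is smooth of dimension $\dim\fl+\dist(\fa,\fl)+\dist(\fl,\fb)$, which equals $\dim\fd/\fk$ by Lemma~\ref{lem:between}(i). The stabilizer of its origin is $\fa\cap\fl\cap\fb=\fk$, so it is $Y_\fk$.
\end{proof}

\subsection{An auxiliary associative algebra}

We use the terms \emph{transverse Lie algebra} and \emph{quantized leaf} from Appendix~\ref{app}. Let $\fe$ be a Lagrangian subalgebra with $\fe\cap\fk=0$, and put
\[
T=O_\fa\ot O_\fe\ot O_\fb,\qquad Q=Q(\fa,\fe,\fb)=T^\fd .
\]
The associativity constraint and the braiding are undeformed whenever one of their arguments is invariant. So $Q$ is an ordinary associative algebra and $T$ is a $Q$-bimodule. The Lie algebra $\fd$ acts freely on $Y=Y_\fa\times Y_\fe\times Y_\fb$. Hence $Q$ is a flat deformation of the power series ring $\ol Q$ of functions on the orbit space, and $\ol T$ is topologically free over $\ol Q$.

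As in Lemma~\ref{lem:sandwich}, $m\circ c=m$ on $T\ot O_\fa$ and on $O_\fb\ot T$. It follows that
\begin{equation}\label{commute}
Q\text{ commutes with the subalgebra }P(\fa,\fb)\subseteq T .
\end{equation}

Let $\xi^{(i)}$ be the action of $\xi\in\fd$ on the $i$-th factor. For $f\in\ol T$ define $\nabla_if\in\fd\ot\ol T$ by $\la\nabla_if,\xi\ra=\xi^{(i)}f$. Modulo $\hb$, the commutator in $T$ divided by $\hb$ is
\[
\{f,g\}=\tfrac12\sum_{i>j}\big(\la\nabla_if,\nabla_jg\ra-\la\nabla_ig,\nabla_jf\ra\big).
\]
We have $\la\nabla_if,\nabla_ig\ra=0$ by \eqref{mut}, and $\sum_i\nabla_iq=0$ for $q\in\ol Q$. Therefore
\begin{equation}\label{ham}
\{q,g\}=\la\nabla_3q,\nabla_2g\ra\qquad\text{for all }q\in\ol Q,\ g\in\ol T .
\end{equation}
So $H_q=\{q,\cdot\,\}$ is a vector field along the factor $Y_\fe$.

The map $q\mapsto(\nabla_iq(0))_i$ identifies the cotangent space of $\ol Q$ with the space of triples $(x_1,x_2,x_3)\in\fa\oplus\fe\oplus\fb$ with zero sum. The Poisson bivector at the origin is the form $\la x_3,x_2'\ra$. Its kernel contains the triples $(x,0,-x)$ with $x\in\fk$.

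Let $q,q'$ have differentials of this kind, with third components $x_3,x_3'$. For $\xi\in\fd$, the invariance of $q'$ and the relation $x_3\in\fa\cap\fb$ give
\begin{equation}\label{transverse}
(\xi^{(3)}\{q,q'\})(0)=(\xi^{(3)}x_3^{(2)}q')(0)=-([\xi,x_3]^{(3)}q')(0)=-\la\xi,[x_3,x_3']\ra .
\end{equation}
If $\fe$ is a complement of both $\fa$ and $\fb$, then $x_3$ ranges over all of $\fb$, so these triples make up the whole kernel. By \eqref{transverse}, \emph{the transverse Lie algebra of $Q$ is then isomorphic to $\fk$.}

\begin{prop}\label{prop:leaf}
If $Q(\fa,\fe,\fb)$ has a quantized leaf, then $(\fa,\fb)$ is quantizable.
\end{prop}

\begin{proof}
Let $\mc J\subseteq Q$ be the ideal of the quantized leaf and put $N=T\ot_Q(Q/\mc J)$. This is a left $T$-module in $\mc C(\fd)$ and a right $Q$-module. It is flat, by Lemma~\ref{lem:flat} applied to the bar complex. Its reduction is the ring of functions on the preimage $\Lambda\subseteq Y$ of the symplectic leaf. The formal submanifold $\Lambda$ is smooth, and its vector fields are generated by $\fd$ and the $H_q$.

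The ideal generated by $I_0$ in $\ol N$ is proper and stable under all these vector fields, so it is zero. Thus $\Lambda$ projects to $Y_\fk\subseteq Y_\fa\times Y_\fb$, and by equivariance this is a submersion. A vertical tangent vector at the origin has the form $\xi+H_q(0)$ with $\xi\in\fk$. By \eqref{ham} the tangent vector defined by $\xi$ equals $H_{q'}(0)$, where $q'$ has differential $(-\xi,0,\xi)$. So the $H_q$ generate the vertical vector fields, and their joint kernel in $\ol N$ is $\ol O_\fk$.

Now let $X=\{n\in N\,|\,qn=nq\text{ for all }q\in Q\}$. It is saturated, and by \eqref{commute} it contains the image of $P(\fa,\fb)$. As $N$ is flat, $\ol X$ is killed by all $H_q$, so $\ol X\subseteq\ol O_\fk$. Lemma~\ref{lem:sandwich} applies.
\end{proof}

\subsection{Quantization of primitive pairs}

In the reductive cases a common complement exists after a small enlargement of $\fd$. Let $\fz=\fu\oplus\fu'$ be an abelian quadratic Lie algebra of dimension $0$ or $2$, with $\fu,\fu'$ Lagrangian.

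\begin{lemma}\label{lem:complement}\mbox{}
\begin{enumerate}
\item If $(\fa\oplus\fu,\fb\oplus\fu')$ is quantizable in $\fd\oplus\fz$, then $(\fa,\fb)$ is quantizable in $\fd$.
\item Let $(\fa,\fb)$ be of type {\rm(I)} or {\rm(II)}, or let it be the pair $(\fa,\fb_0)$ in type {\rm(IV)}. For a suitable $\fz$, the subalgebras $\fa\oplus\fu$ and $\fb\oplus\fu'$ have a common complement which is a Lagrangian subalgebra.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $X$ be the flat quotient for the larger pair. Then $X^\fz$ is a flat algebra in $\mc C(\fd)$ which receives a homomorphism from $P(\fa,\fb)$. Its reduction embeds in $\ol X{}^{\,\fz}$, which is the ring $\ol O_\fk$ formed for $\fd$. Apply Lemma~\ref{lem:sandwich} to $X^\fz$.

(ii) Here $\fd$ is reductive. Each of the two subalgebras is the sum of the nilradical of a parabolic subalgebra of $\fd$ (possibly $\fd$ itself) and the diagonal in a Levi factor of the form $\fm_1\oplus\fm_1^-$. The opposite nilradical and two opposite Borel subalgebras of $\fm_1$ make up a Borel subalgebra of $\fd$ transverse to it. Transversality is an open condition on the flag variety, so there is a Borel subalgebra $\fc$ with $\fc+\fa=\fc+\fb=\fd$.

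The images $\fa_1,\fb_1$ of $\fa\cap\fc$ and $\fb\cap\fc$ are Lagrangian in the abelian algebra $\fc/\fc^\perp$. Choose $\fz$ so that $\dist(\fa_1\oplus\fu,\fb_1\oplus\fu')$ is even. These two subspaces then lie in the same component of the Lagrangian Grassmannian, so they have a common Lagrangian complement. Its preimage in $\fc\oplus\fz$ is as required, because $\fc^\perp\cap\fa=\fc^\perp\cap\fb=0$.
\end{proof}

For types (IV) and (V) we need the following result, which comes from the theory of finite W-algebras and completes work of Losev and others, see \cite{Lo10}. It is stated in \cite{Pr14} for simple Lie algebras, and the semisimple case follows by taking tensor products.

\begin{thrm}[{\cite[Thm.~A and the paragraph following it]{Pr14}}]\label{thm:Premet}
Let $\fk_0$ be a complex semisimple Lie algebra and $\mathbb O\subseteq\fk_0^*$ a nilpotent orbit. There is a two-sided ideal $\mc I\subseteq U(\fk_0)$ such that $S(\fk_0)/\operatorname{gr}\mc I$ is supported on the closure of $\mathbb O$ and has multiplicity one along $\mathbb O$.
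\end{thrm}

The ideal $\operatorname{gr}\mc I$ is invariant under the adjoint group. So near every point of $\mathbb O$ it is the reduced ideal of $\mathbb O$.

\begin{prop}\label{prop:nilpotent}
Let $\fe$ be a Lagrangian subalgebra complementary to both members of a pair $(\fa,\fb_0)$, and let $\fk_0=\fa\cap\fb_0$ be semisimple. Suppose $x\in\fd$ and $y\in\fk_0$ satisfy $[y,x]=2x$. Then $(\fa,\exp(\ad x)(\fb_0))$ is quantizable.
\end{prop}

\begin{proof}
The operator $\ad x$ is nilpotent. Put $\fb_s=\exp(s\ad x)(\fb_0)$. The automorphisms $\exp(\lambda\ad y)$ preserve $\fa$ and $\fb_0$ and rescale $x$, so it suffices to treat one value $s\ne0$. We will linearize the algebra $Q$ at $s=0$ and then expand it around a generic value of $s$.

Let $\F\subset\C$ be a countable subfield over which all the data are defined. Choose an embedding of the field $\F(\!(s)\!)$ into $\C$ over $\F$, which exists for reasons of cardinality. This fixes $s\in\C^\times$. Form $Q^0=Q(\fa,\fe,\fb_0)$ over $\F$ and $Q^s=Q(\fa,\fe,\fb_s)$ over $\C$. View functions on $Y$ as linear forms on $U(\fd)^{\ot3}$, and for $u_i$ defined over $\F$ set
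\[
\rho(f)(u_1\ot u_2\ot u_3)=\sum_{n\ge0}\frac{s^n}{n!}\,f(u_1\ot u_2\ot u_3x^n)\in\F[[s]]\subset\C .
\]
The map $\rho$ sends functions on $Y_\fa\times Y_\fe\times Y_{\fb_0}$ to functions on $Y_\fa\times Y_\fe\times Y_{\fb_s}$. It is multiplicative and commutes with the three actions of $\fd$. Each coefficient of the deformed product is a finite expression in these operations. So $\rho$ induces a homomorphism of $\F[[\hb]]$-algebras $Q^0\to Q^s$.

The transverse Lie algebra of $Q^0$ is $\fk_0$. Lemma~\ref{lem:leaf}(iii) gives a homomorphism from $\mc A=\mc W\ot U^\hb(\fk_0)$ to $Q^0$ under which the generators reduce to a system of coordinates. Compose it with $\rho$ and extend scalars to $\C$. The differentials at the origin of the images of the generators have entries in $\F[[s]]$ and are independent at $s=0$, hence independent. So $\ol Q{}^s$ is the completion of the polynomial ring $\ol{\mc A}=\C[\C^{2k}\times\fk_0^*]$ at some point $(v,\zeta)$. In particular $\mc A$ has dense image in $Q^s$.

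We claim that $\zeta$ is nilpotent. Let $f\in S(\fk_0)$ be an invariant without constant term, defined over $\F$, and let $\phi\in\ol Q{}^0$ be its image. It is Poisson central. Since $\fe$ is a complement of $\fa$ and $\fb_0$, the fields $H_q$ generate all vector fields along $Y_\fe$. So $\phi$ is an invariant function on $Y_\fa\times Y_{\fb_0}$. Invariance under $y$ gives $2n\,\phi(1\ot1\ot x^n)=0$. Hence $f(\zeta)=\rho(\phi)(1\ot1\ot1)=\phi(1\ot1\ot1)=0$, which proves the claim.

Take $\mc I$ as in Theorem~\ref{thm:Premet} for the orbit $\mathbb O$ of $\zeta$. Let $\mc I_\hb\subseteq\mc A$ be the tensor product of $\mc W$ and the Rees ideal of $\mc I$. It is saturated, and its reduction is generated by $\operatorname{gr}\mc I$. As $\mc A$ is Noetherian, there is an exact sequence of left modules
\[
\mc A^{n_2}\to\mc A^{n_1}\to\mc A\to\mc A/\mc I_\hb\to0 .
\]
It remains exact modulo $\hb$, and also after the flat extension from $\ol{\mc A}$ to $\ol Q{}^s$. By Lemma~\ref{lem:flat} the left ideal $Q^s\mc I_\hb$ is saturated. It is finitely generated, hence closed, and it is two-sided by density. Its reduction is the ideal of $\C^{2k}\times\mathbb O$ at $(v,\zeta)$, which is the symplectic leaf. Now Proposition~\ref{prop:leaf} applies.
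\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
We use induction on $\dim\fd$ and, for fixed $\fd$, on $\dist(\fa,\fb)$. By Propositions~\ref{prop:induce} and~\ref{prop:compose} and Lemma~\ref{lem:between}(i), we may assume that the pair is primitive. We go through the list of Theorem~\ref{thm:primitive}.

In types (I) and (II), Lemma~\ref{lem:complement} allows us to assume that there is a common complement $\fe$. This does not change $\fk$. The transverse Lie algebra of $Q(\fa,\fe,\fb)$ is $\fk$, and $H^2(\fk,\C)=0$. So Lemma~\ref{lem:leaf}(i) and Proposition~\ref{prop:leaf} apply.

In type (III) take $\fe=\fb^*$. Scaling $\fb^*$ by $\lambda\in\C^\times$ is an automorphism of $\fd$ which preserves $\fa,\fe,\fb$ and multiplies $t$ by $\lambda$. Combined with $\hb\mapsto\lambda^{-1}\hb$, it makes $Q$ a graded algebra with $\hb$ in degree $1$. The cotangent space consists of the triples $(x+\eta,-\eta,-x)$, with $x\in\fk$ in degree $1$ and $\eta\in\fk^\circ$ in degree $0$. The form $\la x_3,x_2'\ra$ vanishes on it, and by \eqref{transverse} its part of degree $1$ is the Lie algebra $\fk$. So Lemma~\ref{lem:leaf}(ii) and Proposition~\ref{prop:leaf} apply.

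Types (IV) and (V) follow from Proposition~\ref{prop:nilpotent}. The complement is given by Lemma~\ref{lem:complement} in type (IV), and it is $\fa^*$ in type (V).
\end{proof}

\section{Coideal subalgebras and the K-matrix}\label{sec:K}

We return to a quasitriangular Lie bialgebra $(\fg,r)$ and the notation of Section~\ref{sec:double}.

\subsection{The Hopf algebra $U_\hb(\fg)$}

For a flat left $O_\fg$-module $N$ and a flat object $V$ of $\mc C(\fd)$ put
\[
G(N)=(N\ot O_\fe)^\fd,\qquad F(V)=G(O_\fg\ot V).
\]
The reduction of $N\ot O_\fe$ is an equivariant module over $\ol O_\fg\ot\ol O_\fe\cong U(\fd)^*$, that is, a module with a flat connection on a formal disc. By the formal Poincar\'e lemma its first $\fd$-cohomology vanishes, and its invariants are its fibre at the origin. Lemma~\ref{lem:flat}, applied to the Chevalley-Eilenberg complex, shows that
\begin{equation}\label{fibre}
\ol{G(N)}\text{ is the fibre of $\ol N$ at the origin of }Y_\fg .
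\end{equation}
In particular $\eps\ot\id\ot\eps$ identifies $F(V)$ with $V$.

Shuffling the factors as in a braided tensor product, and multiplying in $O_\fg$ and in $O_\fe$, gives a tensor structure $F(V)\ot F(W)\to F(V\ot W)$. The derivatives at the origin of an invariant are obtained from its value $v$ by applying elements of $U(\fd)$ that do not depend on $V$. So the tensor structure is the action of an element $J\in U(\fd)^{\ot2}[[\hb]]$. Its coherence says that $J$ twists $\Phi$ to $1$. Hence $U=U(\fd)[[\hb]]$ is a quasitriangular Hopf algebra with
\[
\Delta=J^{-1}\Delta_0J,\qquad\mc R=J_{21}^{-1}e^{\hb t/2}J .
\]
The first derivatives along $\xi=\xi_\fg+\xi_\fe$ in the factors $O_\fg$ and $O_\fe$ are $-\xi_\fe v$ and $-\xi_\fg v$. So, to first order, the crossings of $V$ with $O_\fg$, of $O_\fe$ with $O_\fg$ and of $O_\fe$ with $W$ each contribute $\frac\hb2(r_\fd)_{21}$, with signs $-,+,-$. Thus $J\equiv1-\frac\hb2(r_\fd)_{21}$ and $\mc R\equiv1+\hb r_\fd$ modulo $\hb^2$.

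For a Lagrangian subalgebra $\fl$, the space $S_\fl=F(O_\fl)$ is a $U$-module algebra with product $\mu\circ J$. By \eqref{mut}, every character $\chi:S_\fl\to\C[[\hb]]$ satisfies
\begin{equation}\label{chichi}
(\chi\ot\chi)\circ\mc R=\chi\ot\chi .
\end{equation}
Characters are understood to be continuous, and they reduce to $\eps$. The homomorphism $\mu:O_\fg\ot O_\fg\to O_\fg$ gives a character $\chi_\fg=G(\mu)$ of $S_\fg$.

\begin{lemma}\label{lem:natural}
Let $f:O_\fg\ot V\to N$ be a morphism of flat left $O_\fg$-modules. Then $\ker G(f)$ is stable under the elements $(\omega\ot\id)(\mc R)$ with $\omega\in U(\fd)^*$. Moreover
\begin{equation}\label{chig}
(\id\ot\chi_\fg)\circ\mc R=\id\ot\chi_\fg .
\end{equation}
\end{lemma}

\begin{proof}
For flat $W$ define two maps
\[
\lambda:G(N)\ot F(W)\to G(N\ot W),\qquad\lambda':F(W)\ot G(N)\to G(N\ot W).
\]
For $\lambda$, apply $c_{N\ot O_\fe,O_\fg}$ and then $c_{O_\fe,W}$. For $\lambda'$, apply $c_{W\ot O_\fe,N}$. In both cases we arrive in $O_\fg\ot N\ot W\ot O_\fe\ot O_\fe$, where we use the action on $N$ and the product of $O_\fe$. Both maps are natural in $N$, and they are bijective by \eqref{fibre}. So $\mc R_N=\mathrm{flip}\circ\lambda^{-1}\lambda'$ is an operator on $F(W)\ot G(N)$ which is natural in $N$.

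Let $N=O_\fg\ot V$. Then $\lambda$ is the tensor structure of $F$, the one extra crossing being absorbed by the commutativity of $O_\fg$. The map $\lambda'$ is the tensor structure followed by $F(c_{W,V})$. So $\mc R_N=\mc R$ in this case, and in particular $\mc R_{O_\fg}=\id$.

For general $N$, naturality gives $(\id\ot G(f))\circ\mc R=\mc R_N\circ(\id\ot G(f))$. Both claims follow on taking $W=U(\fd)^*[[\hb]]$.
\end{proof}

Let $U_\fg$ be the smallest saturated subalgebra of $U$ containing all $(\omega\ot\id)(\mc R)$. Then $\mc R^{\pm1}\in U\ot U_\fg$, and $(\id\ot\Delta)(\mc R)=\mc R_{13}\mc R_{12}$ shows that $\Delta(U_\fg)\subseteq U_\fg\ot U_\fg$. The same identity and \eqref{chig} show that the generators satisfy
\begin{equation}\label{stabg}
\textstyle\sum(\chi_\fg\circ u_{(1)})\ot u_{(2)}=\chi_\fg\ot u .
\end{equation}
This condition defines a saturated subalgebra, so it holds on $U_\fg$. Modulo $\hb$ it characterizes $U(\fg)$ inside $U(\fd)$, by the Poincar\'e-Birkhoff-Witt theorem. On the other hand $\ol U_\fg\supseteq\fg$, because $\mc R\equiv1+\hb r_\fd$. Hence $U_\fg$ is a Hopf subalgebra with $\ol U_\fg=U(\fg)$.

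\begin{defn}
Let $U_\hb(\fg)$ be $U(\fg)[[\hb]]$ with the coproduct twisted by $J_\fg=(\pi\ot\pi)(J)$, and put
\[
R=(\pi\ot\pi)(\mc R_{21}^{-1}).
\]
This is a quasitriangular Hopf algebra, and $R\equiv1+\hb r$ by \eqref{pis}. The Hopf algebra map $\pi:U\to U_\hb(\fg)$ restricts to an isomorphism on $U_\fg$, and we identify $U_\fg$ with $U_\hb(\fg)$ in this way. \fin
\end{defn}

\subsection{The subalgebra $B$}

Let $\fk\subseteq\fg$ be a subalgebra and a Lie coideal, and put $\fl=\fk\oplus\fk^\circ$.

\begin{prop}\label{prop:B}
There is a character $\chi$ of $S_\fl$ such that, with $p(u)=\chi\circ u$,
\[
B=\{u\in U_\fg\,|\,(p\ot\id)\Delta(u)=\chi\ot u\}
\]
is a right coideal subalgebra quantizing $\fk$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:pairs} the pairs $(\fg,\fl)$ and $(\fl,\fe)$ are quantizable. Let $X$ be the flat quotient of $P(\fg,\fl)$ and let $Z$ be as in Proposition~\ref{prop:compose}. Since $\fg\cap\fe=0$, we have $Z\cong P(\fg,\fe)$, so $Z^\fd=\C[[\hb]]$. Taking invariants gives homomorphisms
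\[
S_\fl=(O_\fg\ot O_\fl\ot O_\fe)^\fd\to G(X)\to Z^\fd=\C[[\hb]] .
\]
Let $\chi$ be their composite. By \eqref{fibre} the first map reduces to the restriction of functions from $Y_\fl$ to the $\fg$-orbit of the origin, so it is surjective. Its kernel is saturated, hence $U_\fg$-stable by Lemma~\ref{lem:natural}.

The continuous dual $C$ of $G(X)$ is therefore a flat right $U_\fg$-module coalgebra. The map $p:U_\fg\to C$ is a map of right module coalgebras which reduces to $U(\fg)\to U(\fg)/\fk U(\fg)$. It follows formally that $B$ is a right coideal subalgebra. It is the kernel of the first map in the cobar complex
\[
U_\fg\to C\ot U_\fg\to C\ot C\ot U_\fg .
\]
By the Poincar\'e-Birkhoff-Witt theorem, $U(\fg)\cong\ol C\ot U(\fk)$ as a left $\ol C$-comodule. So the reduced complex is exact in the middle, and its first map has kernel $U(\fk)$. Lemma~\ref{lem:flat} gives $\ol B=U(\fk)$.
\end{proof}

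\subsection{The K-matrix}

\begin{thrm}\label{thm:K}
Let $\fk$ and $B$ be as above, and let $\kappa\in A$ satisfy \eqref{datum}. There is $K\in A[[\hb]]$ with $K\equiv\kappa\bmod\hb$ which satisfies \eqref{K1} and \eqref{K2}, and whose coefficients lie in the span of $U(\fg)\kappa U(\fg)$. If $\kappa=\sigma$ in $A=U(\fg)\rtimes\la\sigma\ra$, then $K$ can be chosen to satisfy \eqref{K3} as well.
\end{thrm}

\begin{proof}
The characters $\chi$ and $\chi_\fg$ each deform a pairing between two $\fd$-modules, and $K$ will be the ratio of the two deformed pairings.

\smallskip
\emph{Step 1: definition of $K$.}
Consider $A$ as a $\fg$-module under left multiplication. Let $V$ be its pullback along $\pi$, and let $V'$ be the pullback of the dual module $A^*$ along $\pi'$. Thus $(u\xi)(v)=\xi(\check\pi(u)v)$ for $u\in U(\fd)$ and $\xi\in V'$, where $\check\pi$ is $\pi'$ followed by the undeformed antipode.

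By Lemma~\ref{lem:CRE} the form $\phi(v\ot\xi)=\xi(\kappa v)$ is $\fl$-invariant. So $\phi=\eps\circ\hat\phi$ for a unique $\fd$-equivariant map $\hat\phi:V\ot V'\to\ol O_\fl$. The map $\hat\phi\circ J:(V\ot V')[[\hb]]\to S_\fl$ is $U$-linear for the coproduct $\Delta$. Put
\[
\beta=\chi\circ\hat\phi\circ J .
\]
By continuity, $\chi=\eps\circ u_\chi$ for some $u_\chi\in1+\hb U$. Writing $\Delta_0(u_\chi)J=\sum y'\ot y''$, we find
\[
\beta(v\ot\xi)=\xi(kv),\qquad k=\textstyle\sum\check\pi(y'')\,\kappa\,\pi(y')\in A[[\hb]].
\]
The same construction for the data $(\fg,\chi_\fg,1)$ in place of $(\fl,\chi,\kappa)$ gives $\beta_\fg$ and $k_\fg\in1+\hb U(\fg)[[\hb]]$. Define
\[
K=k_\fg^{-1}k,\qquad\iota(u)=k_\fg^{-1}\check\pi(u)k_\fg .
\]
Then $K\equiv\kappa$, and for all $u,u'\in U$ we have
\begin{equation}\label{beta}
\beta(uv\ot u'\xi)=\xi\big(k_\fg\,\iota(u')K\pi(u)\,v\big),\qquad
\beta_\fg(uv\ot u'\xi)=\xi\big(k_\fg\,\iota(u')\pi(u)\,v\big).
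\end{equation}

\emph{Step 2: the map $\iota$.}
As $k_\fg$ does not depend on $A$, we may take $A=U(\fg)$ in this step. By \eqref{chig} we have $(\id\ot\beta_\fg)\circ\mc R_{13}\mc R_{12}=\id\ot\beta_\fg$. In view of \eqref{beta} this says $(\id\ot\iota)(\mc R)\,(\id\ot\pi)(\mc R)=1$. Next, $\mc R_{21}\mc R=J^{-1}e^{\hb t}J$, so \eqref{pis} gives $(\pi'\ot\pi)(\mc R^{-1})=(\pi'\ot\pi)(\mc R_{21})$. Since $\iota$ factors through $\pi'$, we obtain
\begin{equation}\label{iota}
(\pi\ot\iota)(\mc R)=R_{21},\qquad(\iota\ot\pi)(\mc R^{-1})=R .
\end{equation}
Let $\epsilon$ and $S$ be the counit and antipode of $U_\hb(\fg)$. For $u\in U_\fg$, equation \eqref{stabg} gives $\chi_\fg\circ u=\epsilon(u)\chi_\fg$. Hence $\sum\iota(u_{(2)})u_{(1)}=\epsilon(u)$, which means that $\iota=S^{-1}$ on $U_\fg$.

\smallskip
\emph{Step 3: proof of \eqref{K1}.}
For $b\in B$ we have $\chi\circ b=\epsilon(b)\chi$, so \eqref{beta} gives $\sum S^{-1}(b_{(2)})Kb_{(1)}=\epsilon(b)K$. Since $B$ is a right coideal,
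\[
Kb=\textstyle\sum b_{(3)}S^{-1}(b_{(2)})Kb_{(1)}=\sum b_{(2)}\epsilon(b_{(1)})K=bK .
\]

\emph{Step 4: proof of \eqref{K2}.}
From \eqref{chichi} and $(\Delta\ot\id)(\mc R)=\mc R_{13}\mc R_{23}$ we get
\[
(\beta\ot\chi)\circ\mc R_{13}=(\beta\ot\chi)\circ\mc R_{23}^{-1}.
\]
Recall that $\mc R^{\pm1}\in U\ot U_\fg$. We rewrite both sides using \eqref{beta} and \eqref{iota}, and place the factor that acts on $S_\fl$ first. The result is $(p\ot\id)(K_2R^{-1})=(p\ot\id)(R_{21}K_2)$. As $p$ is right $U_\fg$-linear, the element $L=R_{21}K_2R$ satisfies
\[
(p\ot\id)(L)=\chi\ot K .
\]
We have $(\Delta\ot\id)(L)=R_{32}L_{13}R_{23}$. Applying $p$ to the first factor gives $\chi\ot L$. So $L\in B\ot A[[\hb]]$.

\smallskip
\emph{Step 5: proof of \eqref{K3}.}
Let $\kappa=\sigma$. Adding \eqref{CRE} to its flip shows that $\sigma\ot\sigma$ fixes $r+r_{21}$. Hence $J_\fg^{-1}\Delta_0J_\fg$ is coassociative on all of $A[[\hb]]$.

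Consider $V\ot V\ot V'\ot V'$. By \eqref{pis} the only nonzero operators $t_{ij}$ on it are $t_{12}$ and $t_{34}$, and they commute. So the morphism from $(V\ot V)\ot(V'\ot V')$ to $(V\ot V')\ot(V\ot V')$ built from associators and $c_{V,V'}$ is the plain permutation. After twisting by $J$ this reads
\[
J_{13,24}\,J_{13}J_{24}\,\mc R_{23}=J_{12,34}\,J_{12}J_{34},
\]
where $J_{12,34}=(\Delta_0\ot\Delta_0)(J)$ and similarly for $J_{13,24}$.

Apply $\chi\circ\mu\circ(\hat\phi_{13}\ot\hat\phi_{24})$ to both sides. As $\chi$ is a character, the left side becomes $(\beta_{13}\ot\beta_{24})\circ\mc R_{23}$, which we evaluate by \eqref{beta} and \eqref{iota}. On the right side, the part in front of $J_{12}J_{34}$ is the pairing of Step 1 for the algebra $A\ot A$ and the element $\Delta_0(\sigma)$. It is therefore given by $\Delta_0(k)$. We obtain
\[
(k_\fg\ot k_\fg)\,K_2RK_1=(\check\pi\ot\check\pi)(J)\;\Delta_0(k)\,J_\fg .
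\]
In the same way $(k_\fg\ot k_\fg)R=(\check\pi\ot\check\pi)(J)\,\Delta_0(k_\fg)J_\fg$. Dividing one by the other gives $\Delta(K)=R^{-1}K_2RK_1$.

Finally, let $\Omega\in U(\fg)$ be the image of $r+r_{21}$ under multiplication. The element $\vartheta=e^{\hb\Omega/2}$ is central in $A[[\hb]]$, and $\Delta(\vartheta)=R_{21}R\,(\vartheta\ot\vartheta)$. So $\vartheta K$ satisfies \eqref{K1}--\eqref{K3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{lem:CRE}, Proposition~\ref{prop:B} and Theorem~\ref{thm:K} give (i)~$\Rightarrow$~(iii) and the last statement. By \eqref{K1} and \eqref{K2}, $K_1$ commutes with $R_{21}K_2R$, so (iii)~$\Rightarrow$~(ii). The first-order term of \eqref{RE} gives (ii)~$\Rightarrow$~(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{matrix}]
The first and second tensor components of $r$ together span a Lie subalgebra $\fg\subseteq\End(V)$, and $(\fg,r)$ is quasitriangular, see \cite{RS88} and \cite[Sec.~5]{EK96}. Apply Theorem~\ref{main} with $A=\End(V)$.
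\end{proof}

\begin{proof}[Proof of Corollary~\ref{limits}]
Condition (ii) says that $\fk$ is a Lie coideal satisfying \eqref{datum} for $\kappa=\sigma$. So it implies (i) by Theorem~\ref{thm:K}. Conversely, assume (i). The three conditions in (ii) follow by reducing modulo $\hb$ the relations \eqref{K1}, $\hb^{-1}(\Delta-\Delta^{\rm op})(B)\subseteq B\ot U_\hb(\fg)+U_\hb(\fg)\ot B$ and $\hb^{-1}(R_{21}K_2R-K_2)\in B\ot A[[\hb]]$.

If $r+r_{21}$ is nondegenerate, then $(\pi,\pi'):\fd\to\fg\oplus\fg$ is bijective. The annihilator of $\sigma$ in $\fd$ is then the graph of $\sigma$, of dimension $\dim\fg$. If it contains $\fk\oplus\fk^\circ$ then the two are equal, so $\fk=\fg^\sigma$. The last claim now follows from Lemma~\ref{lem:CRE}.
\end{proof}

\begin{rmk}\label{rmk:final}\mbox{}
\begin{enumerate}
\item Twisted reflection equations are included. Let $V,W$ be $\fg$-modules and $A=\End(V\oplus W)$. If $\kappa\in\Hom(V,W)$, then $K\in\Hom(V,W)[[\hb]]$ by Theorem~\ref{thm:K}. An automorphism $\varphi$ of $(\fg,r)$ preserves $R$, since the construction of $J$ is natural. If $W$ is the twist of $V$ by $\varphi$, then \eqref{RE} becomes $R_{21}K_2R^\varphi K_1=K_1(R^\varphi)_{21}K_2R$ with $R^\varphi=(\varphi\ot\id)(R)$. This is the equation considered in \cite{RV20}.
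\item Corollary~\ref{matrix} cannot hold for every quantization of $r$. Replacing $\hb$ by $\hb^2$ in a quantization of some $r'$ gives a quantization of $r=0$. Every $\kappa$ satisfies \eqref{CRE} for $r=0$, but it can be quantized for this R-matrix only if it satisfies \eqref{CRE} for $r'$. \fin
\end{enumerate}
\end{rmk}

\appendix

\section{Two lemmas on formal deformations}\label{app}

The methods of this appendix are standard. For the splitting of a Weyl algebra factor compare \cite{We83,Lo10}.

\begin{lemma}\label{lem:flat}
Let $M_2\xrightarrow{f}M_1\xrightarrow{g}M_0$ be a complex of flat, $\hb$-adically complete $\C[[\hb]]$-modules whose reduction is exact in the middle. Then the cokernel of $g$ is flat, and $\ker f$ is saturated with reduction $\ker\ol f$.
\end{lemma}

\begin{proof}
If $g(y)\in\hb M_0$, then $y=f(w)+\hb y'$ for some $w,y'$, and $g(y)=\hb g(y')$. So the cokernel is flat. If $g(y)=0$, then $g(y')=0$, and iteration shows that $y$ lies in the image of $f$. Finally, let $f(w)=\hb y$. Then $g(y)=0$, so $y=f(w')$ and $w-\hb w'\in\ker f$.
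\end{proof}

Let $\F$ be a field of characteristic zero. Let $Q$ be a flat pseudocompact associative $\F[[\hb]]$-algebra such that $\ol Q$ is a ring of power series in finitely many variables. The bracket $\hb^{-1}[\,,]$ induces a Poisson bracket on $\ol Q$. The \emph{transverse Lie algebra} $\ft$ is the kernel of the Poisson bivector on the cotangent space at the origin, with $[df,dg]=d\{f,g\}$. We say that $Q$ \emph{has a quantized leaf} if it has a saturated two-sided ideal which reduces to the ideal of the symplectic leaf through the origin.

We write $\mc W$ for a Weyl algebra over $\F[\hb]$, with generators $a_i,b_i$ ($1\le i\le k$) whose only nonzero commutators are $[b_i,a_i]=\hb$. We write $U^\hb(\ft)$ for the Rees algebra of $U(\ft)$, in which $xy-yx=\hb[x,y]$.

\begin{lemma}\label{lem:leaf}\mbox{}
\begin{enumerate}
\item If $H^2(\ft,\F)=0$, then $Q$ has a quantized leaf.
\item Suppose that $Q$ is graded (in the completed sense), with $\hb$ in degree $1$ and coordinates in degrees $0$ and $1$, and that the bivector vanishes at the origin. If the part $\ft_1\subseteq\ft$ of degree $1$ satisfies $H^2(\ft_1,\F)=0$, then $Q$ has a quantized leaf.
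\item If $\ft$ is semisimple, there is a homomorphism $\mc W\ot U^\hb(\ft)\to Q$ under which the $a_i$, the $b_i$ and a basis of $\ft$ reduce to a system of coordinates of $\ol Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the bivector is nonzero at the origin, and choose $b\in Q$ whose Hamiltonian vector field does not vanish there. The derivation $\hb^{-1}\ad b$ is surjective modulo $\hb$, hence surjective. So $[b,a]=\hb$ for some $a$, and we may assume that $\ol a,\ol b$ vanish at the origin. The derivations $\hb^{-1}\ad b$ and $-\hb^{-1}\ad a$ commute, and in suitable coordinates they reduce to $\partial/\partial\ol a$ and $\partial/\partial\ol b$. By the Poincar\'e lemma and Lemma~\ref{lem:flat}, their joint kernel is a flat deformation of the power series ring in the other coordinates.

Repeating this, we write $Q$ as the completed tensor product of some $\mc W$ and an algebra of the same kind whose bivector vanishes at the origin. This does not change $\ft$. So we may assume that the bivector of $Q$ vanishes at the origin. A quantized leaf is then the kernel of a character $Q\to\F[[\hb]]$.

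(i) Lift coordinates to elements $x_i\in Q$. Each element of $Q$ is a unique series in the ordered monomials, with coefficients in $\F[[\hb]]$. Let $\eps$ be its constant term. Put $\pi_{ij}=\hb^{-1}[x_i,x_j]$, and suppose that
\[
\eps(\pi_{ij})\equiv\hb^N\omega_{ij}\bmod\hb^{N+1},\qquad\omega_{ij}\in\F .
\]
This holds for $N=1$.

Let $M$ be the closed span of the nonempty words in the $x_i$. Such a word differs from its ordered form by an element of $\hb M+\hb^{N+1}\F[[\hb]]$. Hence $\eps(M)\subseteq\hb\,\eps(M)+\hb^{N+1}\F[[\hb]]$, so $\eps(M)\subseteq\hb^{N+1}\F[[\hb]]$. The derivation $\hb^{-1}\ad x_k$ maps words of length at least two into $M$. Therefore
\[
\eps(\hb^{-1}[x_k,\pi_{ij}])\equiv\hb^N\textstyle\sum_lc_{ij}^l\,\omega_{kl}\bmod\hb^{N+1},
\]
where the $c_{ij}^l$ are the structure constants of $\ft$. By the Jacobi identity $\omega$ is a $2$-cocycle, so $\omega_{ij}=\sum_lc_{ij}^l\nu_l$ with $\nu_l\in\F$. Replacing $x_l$ by $x_l+\hb^N\nu_l$ raises $N$ by one. In the limit $\eps(M)=0$, and $\eps$ is a character.

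(ii) Choose the $x_i$ homogeneous. Then $\eps(\pi_{ij})$ is divisible by $\hb$ and homogeneous of degree $\deg x_i+\deg x_j-1$. So it vanishes unless $x_i$ and $x_j$ have degree $1$, and then it equals $\hb\omega_{ij}$. The restriction of $\omega$ to the subalgebra $\ft_1$ is a coboundary. Shift the $x_l$ of degree $1$ as in (i), with $N=1$. They remain homogeneous, and each $\eps(\pi_{ij})$ becomes divisible by $\hb^2$, hence zero.

(iii) By (i) and Whitehead's lemma there is a character. Let $M$ be its kernel and let $M_n$ be the closure of $\sum_{0\le i<n}\hb^iM^{n-i}$. Then $M$ is a Lie algebra under $\hb^{-1}[\,,]$, and $\hb^{-1}[M_m,M_n]\subseteq M_{m+n-1}$. It is the inverse limit of the finite-dimensional Lie algebras $M/M_n$, which are successive abelian extensions of $M/M_2=\ft$. By Whitehead's lemma the identity of $\ft$ lifts step by step to a Lie algebra homomorphism $\ft\to M$. This is the required map.
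\end{proof}

\end{document}
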